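\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}

\newcommand{\PP}{\mathbb{P}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}\newcommand{\KK}{\mathbb{K}}
\renewcommand{\O}{\mathcal{O}}\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}\newcommand{\Z}{\mathcal{Z}}
\newcommand{\sfk}{\mathsf{k}}\newcommand{\sfD}{\mathsf{D}}
\newcommand{\tfk}{\mathfrak{t}}
\newcommand{\pt}{\mathrm{pt}}\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Hilb}{\mathrm{Hilb}}\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\QMod}{\mathrm{QMod}}
\newcommand{\GW}{\mathrm{GW}}\newcommand{\PT}{\mathrm{PT}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
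\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{expl}[theo]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The dual G\"ottsche conjecture]{The dual G\"ottsche conjecture for refined Gromov-Witten invariants of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The refined invariants of a surface are generating series of GW-invariants with a $\lambda$-class. For every smooth projective surface with $p_g=0$, and in every genus, we prove that their coefficients of small codegree are given by a product of four universal series. This is the dual G\"ottsche conjecture proposed by Blomme and M\'evel. For bielliptic and Enriques surfaces we obtain a closed formula and prove the expected quasi-modularity. In general quasi-modularity fails, already for plane curves of genus $2$. The proof goes through the correspondence between GW-invariants and stable pairs on $S\times\CC$, which we establish for every surface $S$.
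\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

\subsubsection{Refined invariants}
On a toric surface, Block and G\"ottsche \cite{BG} upgraded the number of genus $g$ curves through generic points to a symmetric Laurent polynomial in a variable $q$. Their definition is tropical. Bousseau \cite{Bo1,Bo2} showed that the substitution $q=e^{iu}$ turns this polynomial into a generating series of Gromov-Witten invariants with a $\lambda$-class. Such series make sense on any surface. Blomme \cite{Bl} took them as the definition of refined invariants and computed them for bielliptic surfaces; see also \cite{AB,DH}.

If $p_g>0$, all GW-invariants with a point insertion vanish in non-zero classes \cite{KL}. The natural range of the theory is therefore $p_g=0$. It contains the rational, ruled, Enriques and bielliptic surfaces, and many surfaces of Kodaira dimension $1$ and $2$.

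Let $S$ be a smooth complex projective surface with $p_g=0$. We write $K$ for its canonical class, $c_2$ for its Euler characteristic, and $\chi_S=\chi(\O_S)$. For $\beta\in H_2(S,\ZZ)$ and $g\geqslant0$ we set
$$\chi(\beta)=\chi_S+\tfrac12\beta(\beta-K),\qquad g_\beta=1+\tfrac12\beta(\beta+K),\qquad \delta=g_\beta-g,\qquad m=\chi(\beta)-1-\delta.$$
We call $(g,\beta)$ \emph{admissible} if $\beta\neq0$, the class $\beta-K$ is ample, and $\delta,m\geqslant0$. We count curves through $m$ points in a fixed linear system. The second condition is imposed by inserting an oriented basis $\gamma_1,\dots,\gamma_{b_1}$ of $H^3(S,\ZZ)$ modulo torsion, and it is empty when $b_1(S)=0$. For $h\geqslant g$, let
$$N_{h,g,\beta}=\int_{[\overline{\mathcal M}_{h,b_1+m}(S,\beta)]^{\mathrm{vir}}}(-1)^{h-g}\lambda_{h-g}\prod_{j\leqslant b_1}\ev_j^*(\gamma_j)\prod_{j>b_1}\ev_j^*(\pt).$$
With $q=e^{iu}$, the refined invariant and its normalization are
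\begin{equation}\label{eq-def}
\begin{aligned}
BG_{g,\beta}&=\big(2\sin\tfrac u2\big)^{2-2g+K\beta}\sum_{h\geqslant g}N_{h,g,\beta}\,u^{2h-2-K\beta},\\
R_{g,\beta}&=q^\delta(1-q)^{2g-2-K\beta}BG_{g,\beta}.
\end{aligned}
\end{equation}
For $\PP^2$ and the other toric del Pezzo surfaces, $BG_{g,\beta}$ is the Block-G\"ottsche polynomial \cite{Bo2,AB,DH}, which has degree $\delta$. The normalization $R_{g,\beta}$ is the one used in \cite{BM1}. Its $q^i$-coefficient is called the coefficient of \emph{codegree} $i$.

\subsubsection{The G\"ottsche conjecture and its dual}
Fix the number of nodes $\delta$ and let $\beta$ grow. Curve counts then become universal polynomials in $\beta^2$, $K\beta$, $K^2$ and $c_2$, with a multiplicative generating series. This is the G\"ottsche conjecture \cite{Go}, proved in \cite{Tz,KST}. If we fix the genus instead, curve counts are far from polynomial. Brugall\'e and Jaramillo Puentes \cite{BJP} discovered that polynomiality returns, for certain toric surfaces, if one looks at the coefficients of fixed codegree of the refined invariants.

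Blomme \cite[Section 1.3]{Bl} proposed that these polynomials are universal, called this a \emph{dual G\"ottsche conjecture}, and asked whether it holds for non-toric surfaces. Let $p(q)=\prod_{n\geqslant1}(1-q^n)^{-1}$. Blomme and M\'evel \cite[Conjecture 1.1]{BM1} conjectured that, for toric surfaces, $R_{g,\beta}$ is asymptotically of the form
\begin{equation}\label{eq-BM}
p(q)^{c_2}\left(\binom{g_\beta}{g}+Q_g\right),
\end{equation}
where $Q_g$ is a polynomial of degree at most $g$ in $\beta^2$ and $K\beta$ whose coefficients are quasi-modular forms vanishing at $q=0$.

For toric surfaces the leading coefficient is computed in \cite{IM}. For a class of $h$-transverse toric surfaces, universal formulas are known in genus $0$ \cite{Me}, in genus $1$ and in codegree $1$ \cite{BM1}. Abelian surfaces are treated in \cite{BM2}. All these results rely on tropical methods.

\subsection{Results}

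\subsubsection{A universal formula}
Let $L$ be a line bundle of class $\beta$, and let $S^{[n]}$ be the Hilbert scheme of $n$ points. We write $\alpha_i$ and $\alpha_i'$ for the Chern roots of the tautological bundles $L^{[n]}$ and $(L\otimes K)^{[n]}$, and set
\begin{equation}\label{eq-W}
W(q,v)=\sum_{n\geqslant0}q^n\int_{S^{[n]}}c(T_{S^{[n]}})\prod_{i=1}^n\frac{1-v-v\alpha_i}{1-v\alpha'_i}=A_1^{\beta^2}A_2^{K\beta}A_3^{K^2}A_4^{c_2}.
\end{equation}
The factorization comes from \cite{EGL}, and the series $A_j\in1+q\QQ[v][[q]]$ do not depend on $(S,L)$. We denote coefficient extraction by brackets and put
\begin{equation}\label{eq-U}
U_\delta(q)=[z^\delta]\ (1+z)^{\chi(-\beta)}\,W\Big(q,\frac1{1+z}\Big).
\end{equation}
Finally, let $\sfk(\beta)$ be the infimum of $D\cdot D'$ over all decompositions $\beta=D+D'$ into non-zero effective classes. It grows at least linearly when multiples of an ample class are added to $\beta$. For plane curves of degree $d\geqslant2$ it equals $d-1$.

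\begin{theom}[\ref{theo-main}]
Let $p_g(S)=0$ and let $(g,\beta)$ be admissible. Then $BG_{g,\beta}$ is a rational function of $q$. If $\sfk(\beta)\geqslant1$, its expansion at $q=0$ satisfies
$$R_{g,\beta}(q)\equiv U_\delta(q)\mod q^{\sfk(\beta)}.$$
\end{theom}

The number of nodes is arbitrary, and the range of validity does not depend on the genus. This uniformity matters in positive Kodaira dimension, where admissibility forces $g$ to grow with $\beta$. The G\"ottsche conjecture and its dual are two expansions of the function in \eqref{eq-U}. Fixing $\delta$ means expanding at $z=0$, and fixing $g$ means expanding at $z=\infty$.

\begin{theom}[\ref{theo-dual}, dual G\"ottsche conjecture]
There are universal series $C_1,\dots,C_4\in\QQ[[q,s]]$ with the following property. If $p_g(S)=0$ and $(g,\beta)$ is admissible, then for all $i\geqslant0$ with $i<\sfk(\beta)$ and $3i\leqslant\chi(-\beta)$,
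$$[q^i]\,R_{g,\beta}=[q^is^{g-1+\chi_S}]\ C_1^{\beta^2}C_2^{K\beta}C_3^{K^2}C_4^{c_2}.$$
\end{theom}

For $\chi_S=1$ this gives the shape \eqref{eq-BM} in every genus, with $Q_g$ a universal polynomial of degree at most $g$ in the four Chern numbers.

\subsubsection{Regularity of the generating series}
We also settle the quasi-modularity part of the conjecture. Let $E_j=\sum_{a,b\geqslant1}a^{j-1}q^{ab}$ and $\sfD=q\frac{d}{dq}$.

\begin{theom}[\ref{theo-modular}]
All $s$-coefficients of $C_1$ and of $C_4/p$ are quasi-modular forms. This is false for $C_2$ and for $C_3$.
\end{theom}

Quasi-modularity therefore holds in every genus for bielliptic and Enriques surfaces, and Corollary \ref{coro-K0} gives a closed formula for them. On the other hand, for $\chi_S=1$ we find
\begin{equation}\label{eq-Q2}
\begin{gathered}
Q_0=0,\qquad Q_1=-12E_2,\\
Q_2=72E_2^2+(2K\beta+6-12g_\beta)E_2+(K^2+6)\sfD E_2+K^2E_3.
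\end{gathered}
\end{equation}
The first two values extend the results of \cite{Me,BM1}. The series $E_3$ is not quasi-modular, so the quasi-modularity predicted in \cite{BM1} fails for $\PP^2$ in genus $2$.

\subsubsection{Stable pairs}
The series $BG_{g,\beta}$ are the connected equivariant GW-invariants of $S\times\CC$. Their behaviour at $q=0$ cannot be seen on any finite number of them. It is visible on the stable pairs side, which is expanded in $q$. A sheaf-theoretic origin of the asymptotics was suggested in \cite{BM1}.

\begin{theom}[\ref{theo-corr}]
For every smooth projective surface $S$, the equivariant GW/pairs correspondence holds for $S\times\CC$ with insertions from $H^{\geqslant3}(S)$.
\end{theom}

When $-K$ is nef this follows from Pardon's theorem \cite{Pa}. In general we replace $S\times\CC$ by the total space of a positive line bundle, to which Pardon's theorem applies. After blowing up $S$, both theories satisfy invertible linear recurrences in the line bundle, and these bring us back to the trivial bundle.

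The low order terms in $q$ then come from relative Hilbert schemes of points. We compute them by the method of Kool, Shende and Thomas \cite{KST,KT}. G\"ottsche and Shende conjectured a formula of the shape \eqref{eq-U} for their $\chi_y$-refined node polynomials, including the bound $3i$ \cite[Section 5.4]{GS}. We make no claim about those invariants.

\subsection{Possible directions}
For $p_g>0$, the formula \eqref{eq-U} should govern the reduced invariants of \cite{KT}. What is missing is a reduced version of Theorem \ref{theo-corr}. We also do not give closed forms for $A_2$ and $A_3$, although Section \ref{sec-explicit} expresses them through a sum over partitions.

\subsection{Organization of the paper}
Section \ref{sec-hilb} gathers facts about curves and points on a surface. Section \ref{sec-corr} proves the correspondence for $S\times\CC$. Section \ref{sec-comp} computes the stable pairs side and proves the two main theorems. Section \ref{sec-reg} studies the universal series.

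\section{Curves and points on a surface}\label{sec-hilb}

\subsection{Connectedness of a class}

\begin{lem}\label{lem-conn}
\begin{enumerate}[label=(\roman*)]
\item Assume $\sfk(\beta)\geqslant0$. If $D_1,\dots,D_r$ are $r\geqslant2$ non-zero effective divisors of total class $\beta$, then
$\sum_j\chi(\O_{D_j})\geqslant1-g_\beta+\sfk(\beta)$.
\item If $\beta$ is ample, then $\sfk(\beta)\geqslant\frac12\min_C\beta\cdot C$, where $C$ runs over the curves of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
By adjunction, $\sum_j\chi(\O_{D_j})=1-g_\beta+\frac12\sum_jD_j(\beta-D_j)$. Each term of the last sum is at least $\sfk(\beta)$, which gives (i). For (ii), write $\beta=D+D'$ with $\beta D\leqslant\beta^2/2$. The Hodge index theorem gives $D^2\leqslant(\beta D)^2/\beta^2\leqslant\beta D/2$. Hence $DD'=\beta D-D^2\geqslant\beta D/2$.
\end{proof}

\subsection{Linear systems}\label{sec-linear}
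Let $\Hilb_\beta$ be the Hilbert scheme of effective divisors of class $\beta$, and let $\D\subset S\times\Hilb_\beta$ be the universal divisor. For $\gamma\in H^*(S,\QQ)$, we define $\mu(\gamma)\in H^{*-2}(\Hilb_\beta,\QQ)$ by integrating $[\D]\cup\gamma$ over $S$. These classes are additive with respect to the sum of divisors. An \emph{insertion} is a product of classes $\mu(\gamma)$ with $\deg\gamma\geqslant3$.

Assume that $p_g=0$ and that $(g,\beta)$ is admissible. By Kodaira vanishing, $\Hilb_\beta$ is a projective bundle over $\Pic^\beta(S)$ with fibers $|L|=\PP^{\chi(\beta)-1}$. Its dimension is $\frac12\beta(\beta-K)=\frac12b_1+m+\delta$. The class $\mu(\pt)$ restricts to the hyperplane class $H$ on each fiber. The classes $\mu(\gamma_j)$ are pulled back from a basis of $H^1(\Pic^\beta(S),\ZZ)$, and we orient $(\gamma_j)$ so that their product is the class of a fiber. Thus the insertion
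\begin{equation}\label{eq-eta}
\eta_m=\mu(\gamma_1)\cdots\mu(\gamma_{b_1})\,\mu(\pt)^m
\end{equation}
is Poincar\'e dual to a linear subsystem $\PP^\delta\subset|L|$.

\subsection{The universal series}
The series \eqref{eq-W} is defined for any line bundle on any smooth projective surface. Its coefficients are universal polynomials in the four Chern numbers \cite[Theorem 4.1]{EGL}, and it is multiplicative under disjoint union. This gives the factorization, as in \cite[Theorem 4.2]{EGL}.

\begin{lem}\label{lem-W}
We have $W(q,0)=p(q)^{c_2}$, and $[q^n]W$ is a polynomial of degree at most $3n$ in $v$. Moreover,
$$\sum_{n\geqslant0}(-q)^n\int_{S^{[n]}\times\PP^\delta}c(T_{S^{[n]}})(1-H)^{\chi(-\beta)}\prod_{i=1}^n\frac{H+\alpha_i}{1-H-\alpha_i'}=(-1)^\delta U_\delta(q).$$
\end{lem}

\begin{proof}
At $v=0$ we get G\"ottsche's series of the Euler characteristics of $S^{[n]}$. The numerator in \eqref{eq-W} has degree $n$ in $v$, and the expansion of the denominator stops at $v^{2n}$. For the last formula, put $H=-z$ and $v=1/(1+z)$. Integration over $\PP^\delta$ becomes $(-1)^\delta[z^\delta]$, and
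\[-\frac{H+\alpha_i}{1-H-\alpha_i'}=\frac{1-v-v\alpha_i}{1-v\alpha_i'}.\qedhere\]
\end{proof}

\section{Gromov-Witten invariants and stable pairs}\label{sec-corr}

In this section $S$ is any smooth connected projective surface.

\subsection{Definitions}
For a line bundle $B$ on $S$, let $X_B$ be its total space. The torus $T=\CC^*$ scales the fibers with weight $t$. A class $\beta\in H_2(X_B,\ZZ)=H_2(S,\ZZ)$ has anticanonical degree $d=(B-K)\beta$.

Let $\overline{\mathcal M}'_h(X_B,\beta)$ be the space of genus $h$ stable maps with possibly disconnected domain and no contracted connected component. Let $P_n(X_B,\beta)$ be the space of stable pairs $\O_{X_B}\to\F$ with $\chi(\F)=n$ \cite{PT1}. Here $\F$ is pure of dimension one with compact support, and the section has finite cokernel. Both spaces have virtual dimension $d$ and compact $T$-fixed locus, so their integrals are defined by localization \cite{GP}.

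Pushing the underlying cycle to $S$ gives continuous $T$-invariant maps to $\Hilb_\beta$. The pull-back of $\mu(\gamma)$ is the usual primary insertion of $\gamma$. For an insertion $\eta$ we set
\begin{align*}
Z^\GW_\beta(S,B\,|\,\eta)&=(-iu)^d\sum_hu^{2h-2}\int_{[\overline{\mathcal M}'_h(X_B,\beta)]^{\mathrm{vir}}}\eta\ \in\CC(t)((u)),\\
Z^\PT_\beta(S,B\,|\,\eta)&=q^{-d/2}\sum_n(-q)^n\int_{[P_n(X_B,\beta)]^{\mathrm{vir}}}\eta\ \in\CC(t)((q^{1/2})).
\end{align*}
We omit $B$ when it is trivial. We omit the superscript in statements that hold in each of the two theories. The field $\KK=\CC(t)(q^{1/2})$ embeds in both fields of Laurent series, in the first one through $q^{1/2}=e^{iu/2}$.

\begin{defi}[\cite{MNOP,PT1}]
The pair $(S,B)$ \emph{satisfies the correspondence} if, for every $\beta$ and every insertion $\eta$, the two series are expansions of the same element of $\KK$.
\end{defi}

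\begin{theo}\label{theo-corr}
For every smooth projective surface $S$, the pair $(S,\O_S)$ satisfies the correspondence.
\end{theo}

We use the degeneration formulas for stable maps \cite{Li} and for stable pairs \cite{LW,MPT}, in their equivariant form for targets with compact fixed locus, as in \cite{BP,MPT}. Consider curves of intersection number $e$ with a gluing surface $Y$. Their relative series are vectors in a finite dimensional \emph{state space}. For pairs it is the localized equivariant cohomology of $Y^{[e]}$, and for maps it is spanned by the cohomology weighted partitions of $e$. The degeneration formula contracts the relative series of the two sides with a non-degenerate pairing $\langle\cdot,\cdot\rangle$, in which we include the usual powers of $u$ or $q$. In each degeneration below, the total space maps to the surface being degenerated, so the formula holds separately for each integral curve class.

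\subsection{Positive line bundles}
We use the following case of Pardon's theorem.

\begin{theo}[{\cite[Theorem 1.7]{Pa}}]\label{theo-Pardon}
Let $\mathcal X\to\PP^r$ be a smooth family of threefolds, not necessarily proper. Assume that every compact curve in a fiber has non-negative anticanonical degree. Let $\theta$ be a compactly supported cohomology class on the space of compact $1$-cycles of anticanonical degree $d$ in the fibers. Then the family GW and stable pairs series of $\theta$, normalized as above, are expansions of the same rational function of $q^{1/2}=e^{iu/2}$.
\end{theo}

\begin{prop}\label{prop-nef}
If $B-K$ is nef, then $(S,B)$ satisfies the correspondence.
\end{prop}

\begin{proof}
Let $\Z$ be the space of compact $1$-cycles of class $\beta$ in $X_B$. It is a $T$-invariant Zariski open subset of a Chow variety of the projective completion of $B$. A fixed cycle lies in the zero section, so $\Z^T$ is compact. By the localization theorem, the restriction $H^*_{T,c}(\Z,\QQ)\to H^*_T(\Z^T,\QQ)$ becomes an isomorphism after inverting $t$. Hence, for $a$ large, there is a class $\theta\in H^{2a}_{T,c}(\Z,\QQ)$ which restricts to $t^a$.

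Each of our moduli spaces $M$ is proper over $\Z$. Virtual localization gives
$$\int_{[M]^{\mathrm{vir}}}\theta\eta=t^a\int_{[M]^{\mathrm{vir}}}\eta,$$
where the left side is defined without localizing. Both sides vanish if $\eta$ has odd degree. Otherwise the left side equals $c_Mt^r$, with $c_M\in\QQ$ and $r=a+\frac12\deg\eta-d$. The exponent $r$ does not depend on $M$, and we may assume $r\geqslant0$.

The number $c_M$ can be computed on the mixed space $M\times_T(\CC^{r+1}\setminus0)$. This is the moduli space of the family $X_B\times_T(\CC^{r+1}\setminus0)\to\PP^r$, and $\theta\eta$ induces a compactly supported class on its cycle space. The anticanonical class of $X_B$ is the pull-back of $B-K$, so Theorem \ref{theo-Pardon} applies.
\end{proof}

\subsection{Twisting along a fiber}
Assume that $S$ has a morphism to $\PP^1$ with a smooth connected fiber $F$. The operators in the next proof are modelled on the level-changing operators for local curves \cite{BP}.

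\begin{lem}\label{lem-rec}
In each theory, $\sum_{k\geqslant0}Z_\beta(S,B(kF)\,|\,\eta)\,\xi^k$ is a rational function of $\xi$ over the field of Laurent series, and it vanishes at $\xi=\infty$.
\end{lem}

\begin{proof}
We may assume $e=\beta\cdot F\geqslant0$, since otherwise every term is zero. The normalizing factors form a geometric progression in $k$, so we may ignore them. Let $Y$ be the total space of $B|_F$. For $k\in\ZZ$, let $Y_k$ be the total space of $B|_F\boxtimes\O(k)$ on $F\times\PP^1$. It fibers over $\PP^1$ with fiber $Y$.

Degenerate $S$ to the normal cone of $F$, with special fiber $S\cup_F(F\times\PP^1)$. Twist the pull-back of $B$ by $k$ times the strict transform of $F\times\CC$. This degenerates $X_{B(kF)}$ to $X_B\cup_YY_k$. The classes occurring in $\eta$ have degree at least $3$. Their pull-backs to $F\times\PP^1$ factor through $F$, so they vanish. In the same way $Y_{k+k'}$ degenerates to $Y_k\cup_YY_{k'}$.

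Choose $N\geqslant0$ such that $\beta-jF$ is not effective for $j>N$. Let $V$ be the degree $e$ state space of $Y$, tensored with $\QQ[Q]/(Q^{N+1})$. It has finite dimension over the field of Laurent series. We give weight $Q^j$ to the curves of class $e[\PP^1]+j[F]$ in $Y_k$, and define the following objects.
\begin{itemize}[label=$\ast$]
\item The series of $Y_k$ relative to two fibers gives an endomorphism $M_k$ of $V$.
\item The series of $Y_0$ relative to one fiber gives a vector $c\in V$.
\item The linear form $\varphi$ on $V$ pairs the $Q^j$-coefficient with the series of $X_B$ relative to $Y$, in class $\beta-jF$ and with insertion $\eta$, and sums over $j$.
\end{itemize}
The degeneration formula reads
$$M_kM_{k'}=M_{k+k'},\qquad Z_\beta(S,B(kF)\,|\,\eta)=\varphi(M_kc).$$
So $M_0$ is a projector, and $M_1$ restricts to an automorphism of its image, with inverse $M_{-1}$. Our series equals $\varphi\big((1-\xi M_1)^{-1}M_0c\big)$. It is rational, and it vanishes at infinity because $M_1$ is invertible on the image of $M_0$.
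\end{proof}

\begin{prop}\label{prop-descent}
If $(S,B(kF))$ satisfies the correspondence for all $k\geqslant k_0$, then so does $(S,B)$.
\end{prop}

\begin{proof}
We may assume $k_0\geqslant1$. Fix $\beta$ and $\eta$. The two series of Lemma \ref{lem-rec} have the same tail $G(\xi)\in\xi^{k_0}\KK[[\xi]]$. This tail is rational over an extension of $\KK$. The existence of a linear recurrence is a linear condition, so $G\in\KK(\xi)$. In each theory the full series vanishes at infinity. Hence the sum of its first $k_0$ terms is minus the polynomial part of $G$. This polynomial lies in $\KK[\xi]$ and is the same for both theories. We conclude by taking its constant term.
\end{proof}

\subsection{Blowing up a point}

\begin{prop}\label{prop-blowup}
Let $\pi:\widetilde S\to S$ be the blow-up of a point, with exceptional curve $\Gamma$, and let $\psi=Z_\Gamma(\widetilde S\,|\,1)$. In each theory,
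$$Z_\beta(S\,|\,\eta)=\sum_{j\geqslant0}\frac{(-\psi)^j}{j!}\,Z_{\pi^*\beta-j\Gamma}(\widetilde S\,|\,\eta).$$
The sum is finite. In particular, if $(\widetilde S,\O)$ satisfies the correspondence, so does $(S,\O)$.
\end{prop}

\begin{proof}
The normalizing factors on the two sides agree, and we ignore them. Let $\FF$ be the blow-up of $\PP^2$ at a point. Let $\Gamma'$ be its exceptional curve, $\ell$ a line disjoint from $\Gamma'$, and $f=\ell-\Gamma'$ the class of the ruling. Deformation to the normal cone degenerates $S$ to $\widetilde S\cup\PP^2$ and $\widetilde S$ to $\widetilde S\cup\FF$. In both cases $\Gamma$ is glued to $\ell$, and the insertions stay on $\widetilde S$.

Let $v_e$ be the series of $\widetilde S\times\CC$ relative to $\Gamma\times\CC$, in class $\pi^*\beta-e\Gamma$ and with insertion $\eta$. Let $c_e$ be the series of $\PP^2\times\CC$ in class $e\ell$, and $c_{e,j}$ that of $\FF\times\CC$ in class $ef+j\Gamma'$, both relative to $\ell\times\CC$. For $b\geqslant0$ the degeneration formula gives
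$$Z_\beta(S\,|\,\eta)=\sum_{e\geqslant0}\langle v_e,c_e\rangle,\qquad Z_{\pi^*\beta-b\Gamma}(\widetilde S\,|\,\eta)=\sum_{j\geqslant0}\langle v_{b+j},c_{b+j,j}\rangle.$$
Applied to the class $\Gamma$, it gives $\psi=c_{0,1}$. We claim that
\begin{equation}\label{eq-caps}
c_e=0\ \text{ for }e>0,\qquad c_{e,j}=\frac{\psi^j}{j!}\,c_{e,0}.
\end{equation}
Granting this, the first sum equals $v_0$. The second is a triangular system in the quantities $\langle v_e,c_{e,0}\rangle$, and solving it for $\langle v_0,c_{0,0}\rangle=v_0$ gives the result.

\emph{Stable maps.} By localization, the integrals are taken over relative maps to $\PP^2$ or $\FF$, with one $\lambda$-class on each connected component. On a component of genus $h$ with $r$ contact points, the $\lambda$-class and the relative conditions have total complex degree at most $h+r$. For $\PP^2$ and degree $e>0$, the virtual dimension is $h+r+2e-1$, so the contribution vanishes. For $\FF$ and class $ef+j\Gamma'$ it is $h+r+e+j-1$, so only components of class $f$ or $\Gamma'$ contribute. This proves \eqref{eq-caps}.

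\emph{Stable pairs.} A compact connected curve lies over a single point of $\CC$. For $\PP^2$, every connected component meets the relative divisor, so the boundary map to $(\ell\times\CC)^{[e]}$ is proper. The virtual dimension is $3e$ and the target has dimension $2e$. Hence the push-forward of the virtual class vanishes for $e>0$.

For $\FF$, give each point $y\in\CC$ a multiplicity equal to the intersection number of $f$ with the part of the curve lying over $y$. Together with the boundary map, this defines a continuous equivariant map
$$\rho:P_{e,j}\longrightarrow(\ell\times\CC)^{[e]}\times\Sym^j\CC,$$
where $P_{e,j}$ is the space of relative pairs of class $ef+j\Gamma'$. The class $\ell+f$ is ample, so $\rho$ records the position in $\CC$ of every connected component. It is therefore proper for each value of the Euler characteristic. The target is smooth and connected, and its dimension $2e+j$ equals the virtual dimension. So the generating series of the classes $\rho_*[P_{e,j}]^{\mathrm{vir}}$ is the fundamental class times a series $n_{e,j}\in\QQ((q))$.

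We compute $n_{e,j}$ over the open set where the $j$ points are distinct and avoid the image in $\CC$ of the subscheme. There, a pair is the disjoint union of a relative pair of class $ef$ and of $j$ pairs of class $\Gamma'$, which do not meet the relative divisor. This part of $P_{e,j}$ is the free $\mathfrak S_j$-quotient of an open subset of $P_{e,0}\times P_{0,1}^j$, and it carries the product obstruction theory. Hence $n_{e,j}=n_{e,0}\,n_{0,1}^j$. Since $\int_{\Sym^j\CC}1=1/(j!\,t^j)$, we obtain \eqref{eq-caps}.
\end{proof}

\subsection{Proof of the correspondence}

\begin{proof}[Proof of Theorem \ref{theo-corr}]
Choose a finite morphism $S\to\PP^2$ and three non-collinear points outside its branch locus. Let $\widetilde S$ be the blow-up of their preimages. Projection from the three points gives three morphisms $\widetilde S\to\PP^1$. Their general fibers $F_1,F_2,F_3$ are smooth, and they are connected because they are isomorphic to ample divisors of $S$. The blow-up of $\PP^2$ at the three points embeds in $(\PP^1)^3$. Thus $\widetilde S\to(\PP^1)^3$ is finite and $F_1+F_2+F_3$ is ample.

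By Proposition \ref{prop-nef}, there is $k_0$ such that $(\widetilde S,\O(k_1F_1+k_2F_2+k_3F_3))$ satisfies the correspondence whenever $k_1,k_2,k_3\geqslant k_0$. Proposition \ref{prop-descent} allows us to set $k_1=0$, then $k_2=0$, then $k_3=0$. We return to $S$ by repeated use of Proposition \ref{prop-blowup}.
\end{proof}

\section{Computation of the refined invariants}\label{sec-comp}

We now assume that $p_g(S)=0$ and that $(g,\beta)$ is admissible. We take $X=S\times\CC$, so that $d=-K\beta$, and we use the insertion $\eta_m$ of \eqref{eq-eta}.

\subsection{From refined invariants to stable pairs}
In each theory we define the connected series
\begin{equation}\label{eq-log}
Z^\circ_\beta=\sum_{r\geqslant1}\frac{(-1)^{r-1}}r\sum_{\beta_1+\dots+\beta_r=\beta}Z_{\beta_1,\dots,\beta_r}.
\end{equation}
The classes $\beta_i$ are non-zero and effective, so the sum is finite. The series $Z_{\beta_1,\dots,\beta_r}$ is obtained by integrating $\eta_m$ over the product of the $r$ moduli spaces, which maps to $\Hilb_\beta$ by adding the divisors. Since $\mu$ is additive, it is a signed sum of products of series $Z_{\beta_i}(S\,|\,\cdot\,)$, given by the same formula in both theories. By Theorem \ref{theo-corr}, the two versions of $Z^\circ_\beta$ are the same element of $\KK$.

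On the GW side, \eqref{eq-log} extracts the contribution of connected curves. In genus $h$, the inverse Euler class of the virtual normal bundle is $\sum_j(-1)^j\lambda_jt^{h-1-j}$. Only $j=h-g$ has the right degree, so
$$Z^\circ_\beta=t^{g-1}(-i)^d\big(2\sin\tfrac u2\big)^{2g-2+d}BG_{g,\beta}.$$
From now on we set $t=1$. As $2\sin\frac u2=iq^{-1/2}(1-q)$, we obtain
\begin{equation}\label{eq-RZ}
R_{g,\beta}=(-1)^{g-1}q^{g_\beta-1}\cdot q^{d/2}Z^{\circ,\PT}_\beta.
\end{equation}
The right side lies both in $\CC(q^{1/2})$ and in $\QQ((q))$. Hence $R_{g,\beta}$ and $BG_{g,\beta}$ belong to $\QQ(q)$.

\subsection{The fixed loci}
Let $y$ be the coordinate on $\CC$, and let $\O_X\to\F$ be a $T$-fixed stable pair. The image of the section is the structure sheaf of an invariant curve $C$. Since $\O_C$ is pure, its weight decomposition is
$$\O_C=\bigoplus_{j=0}^{l-1}\O_{D_j}\,y^j$$
for some non-zero effective divisors $D_0\geqslant\dots\geqslant D_{l-1}$ of $S$. We call them the \emph{layers} of the pair. The pair maps to the point $\sum D_j$ of the Hilbert scheme, and
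\begin{equation}\label{eq-layers}
\chi(\F)\geqslant\chi(\O_C)=\sum_j\chi(\O_{D_j}).
\end{equation}

If there is one layer, then $y\F$ has finite support, so it vanishes by purity. The pair is then a stable pair on $S$, and $\F$ has weight zero. In a family of fixed pairs the weight spaces of $\F$ are flat. So the pairs with one layer form an open and closed subscheme of $P_n(X,\beta)^T$, isomorphic to the space $P_n(S,\beta)$ of stable pairs on $S$.

\subsection{Pairs with one layer}
The following computation is the analogue for $S\times\CC$ of the one in \cite{KT}.

\begin{prop}\label{prop-one-layer}
The pairs with one layer in the term $r=1$ of \eqref{eq-log} contribute $U_\delta(q)$ to \eqref{eq-RZ}.
\end{prop}

\begin{proof}
Let $P=P_{1-g_\beta+n}(S,\beta)$. It is empty unless $n\geqslant0$.

\textbf{Step 1: the moduli space.} By \cite[Proposition B.8]{PT2}, $P$ is the relative Hilbert scheme of length $n$ subschemes $\zeta$ of the curves $D\in\Hilb_\beta$. The sheaf $\F$ is the dual on $D$ of the ideal of $\zeta$ in $D$. In the K-theory of $S\times P$ this gives
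$$I:=\O-\F=\big(I_\zeta(\D)\big)^\vee.$$
The scheme $P\subset S^{[n]}\times\Hilb_\beta$ is the zero locus of a section of the rank $n$ bundle $\O(\D)^{[n]}$. The subschemes of $S$ of length $a$ supported at a given point form a family of dimension $a-1$ \cite{Br}. Hence the fibers of $P\to\Hilb_\beta$ have dimension at most $n$, even over non-reduced curves. So $P$ has pure codimension $n$, and its class is $c_n(\O(\D)^{[n]})$.

\textbf{Step 2: the virtual class.} Let $\tfk$ be the weight one character of $T$, and write $\chi(\cdot,\cdot)$ for the class of $R\mathrm{Hom}$ on $S$, taken relatively to $P$. The virtual tangent bundle of $P_\bullet(X,\beta)$ is $\chi_X(\O,\F)+\chi_X(\F,\O)-\chi_X(\F,\F)$. The normal bundle of $S$ in $X$ is $\tfk$, so
$$\chi_X(\F,\F)=(1-\tfk)\chi(\F,\F),\qquad\chi_X(\F,\O)=-\tfk\,\chi(\F,\O).$$
The fixed part is $\chi(\O,\F)-\chi(\F,\F)$. Its rank is
$$1-g_\beta+n+\beta^2=n+\tfrac12\beta(\beta-K)=\dim P.$$
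The virtual class of $P$ is therefore its fundamental class.

\textbf{Step 3: the normal bundle.} The moving part is
$$N=\tfk\big(\chi(\F,\F)-\chi(\F,\O)\big)=\tfk\big(\chi(I,I)-\chi(\O,I)\big).$$
We have $\chi(I,I)=\chi(I_\zeta,I_\zeta)=\chi_S\cdot\O-T_{S^{[n]}}$. By Serre duality, $\chi(\O,I)$ is dual to $\chi(\O,I_\zeta(\D)\otimes K)$. Over a linear system $|L|$ we have $\O(\D)=L\boxtimes\O(1)$, and $\chi(L\otimes K)=\chi(-\beta)$. Thus, over $|L|$,
$$N=\tfk\Big(\chi_S\cdot\O-T_{S^{[n]}}-\chi(-\beta)\cdot\O(-1)+\big((L\otimes K)^{[n]}\big)^\vee\otimes\O(-1)\Big).$$
At $t=1$ this gives
\begin{equation}\label{eq-normal}
\frac1{e(N)}=\frac{c(T_{S^{[n]}})(1-H)^{\chi(-\beta)}}{\prod_i(1-H-\alpha'_i)}.
\end{equation}

\textbf{Step 4: integration.} The insertion $\eta_m$ restricts the integral to $S^{[n]}\times\PP^\delta$, where the class of $P$ is $\prod_i(H+\alpha_i)$. By Lemma \ref{lem-W}, the contribution to $q^{d/2}Z^{\circ,\PT}_\beta$ is $(-q)^{1-g_\beta}(-1)^\delta U_\delta$. The signs and the powers of $q$ cancel in \eqref{eq-RZ}.
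\end{proof}

\subsection{The universal formula}

\begin{theo}\label{theo-main}
Let $p_g(S)=0$ and let $(g,\beta)$ be admissible. Then $BG_{g,\beta}\in\QQ(q)$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $\sfk(\beta)\geqslant1$, then $R_{g,\beta}\equiv U_\delta\mod q^{\sfk(\beta)}$.
\item If the non-integral curves have codimension greater than $\delta$ in $\Hilb_\beta$, then $R_{g,\beta}=U_\delta$.
\end{enumerate}
\end{theo}

\begin{proof}
Rationality follows from \eqref{eq-RZ}. We apply localization to every term of \eqref{eq-log}. By Proposition \ref{prop-one-layer}, $R_{g,\beta}-U_\delta$ comes from the tuples of fixed pairs with at least two layers in total. These layers add up to a divisor of class $\beta$. By \eqref{eq-layers} and Lemma \ref{lem-conn}, the total Euler characteristic of such a tuple is at least $1-g_\beta+\sfk(\beta)$. Its contribution to \eqref{eq-RZ} is then divisible by $q^{\sfk(\beta)}$, which proves (i).

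The same tuples map to the closed set of non-integral curves in $\Hilb_\beta$. The class $\eta_m$ has complex degree $\dim\Hilb_\beta-\delta$. Under the assumption of (ii) it restricts to zero on this set, so these tuples do not contribute.
\end{proof}

We now set $v=s/(1+s)$ and define
$$C_1=(1+s)^{\frac12}A_1,\quad C_2=(1+s)^{\frac12}A_2,\quad C_3=(1+s)^{\frac1{12}}A_3,\quad C_4=(1+s)^{\frac1{12}}A_4.$$
By Noether's formula,
$$AR(q,s):=C_1^{\beta^2}C_2^{K\beta}C_3^{K^2}C_4^{c_2}=(1+s)^{\chi(-\beta)}\,W\Big(q,\frac s{1+s}\Big).$$

\begin{theo}\label{theo-dual}
Let $p_g(S)=0$ and let $(g,\beta)$ be admissible. If $0\leqslant i<\sfk(\beta)$ and $3i\leqslant\chi(-\beta)$, then
$$[q^i]\,R_{g,\beta}=[q^is^{g-1+\chi_S}]\,AR(q,s).$$
Moreover, for every $j\geqslant0$,
$$[s^j]\,AR=p^{c_2}\left(\binom{\chi(-\beta)}{j}+Q_j\right),$$
where $Q_j$ is a universal polynomial of degree at most $j$ in $\beta^2,K\beta,K^2,c_2$, with coefficients in $q\QQ[[q]]$.
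\end{theo}

\begin{proof}
Let $M=\chi(-\beta)$ and $G(z)=[q^i]\,(1+z)^MW(q,1/(1+z))$. Since $3i\leqslant M$, Lemma \ref{lem-W} shows that $G$ is a polynomial of degree at most $M$. Its reciprocal polynomial $s^MG(1/s)$ is $[q^i]AR$. Hence $[z^\delta]G=[q^is^{M-\delta}]AR$. As $M-\delta=g-1+\chi_S$, the first claim follows from Theorem \ref{theo-main}.

For the second claim, note that $\log(W/p^{c_2})$ is linear in the Chern numbers, with coefficients in $qs\,\QQ[[q,s]]$. It suffices to expand its exponential.
\end{proof}

\begin{expl}
Integrating over $S^{[1]}=S$ gives
$$[q^1]W=-v^3\beta^2+2v^2(1-v)K\beta-v(1-v)^2K^2+(1-v)c_2.$$
With $v=s/(1+s)$, this is the codegree $1$ formula found in \cite{BM1} by floor diagrams.
\end{expl}

\begin{expl}
Let $S$ be a fake projective plane, and let $\beta$ be numerically equivalent to $a\geqslant4$ times the ample generator. The Chern numbers are $(a^2,3a,9,3)$, and $\sfk(\beta)\geqslant a-1$. In every genus $3a+1\leqslant g\leqslant g_\beta$, the first $a-1$ coefficients of $R_{g,\beta}$ are obtained from the formula for $\delta$-nodal plane curves by evaluating it in degree $-a$.
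\end{expl}

\section{Regularity of the generating series}\label{sec-reg}

\subsection{Surfaces with numerically trivial canonical class}
The series $A_1$ and $A_4$ can be read on K3 surfaces. Set $\partial=w\frac{\partial}{\partial w}$ and
\begin{align*}
\Xi(q,w)&=\sum_{n,k\geqslant1}n(1-q^k)^2q^{k(n-1)}w^{nk},\\
\Theta(q,w)&=w(1-w)^2\prod_{j\geqslant1}(1-q^jw^j)^{20}(1-q^jw^{j-1})^2(1-q^jw^{j+1})^2.
\end{align*}
Since $\Xi=(1-q)^2w+O(w^2)$, the change of variable $z=\Xi(q,w)$ is invertible over $\QQ[[q]]$.

\begin{prop}\label{prop-K3}
For $v=1/(1+z)$ and $z=\Xi(q,w)$, we have
$$(1+z)A_1^2=\frac\Xi w,\qquad(1+z)^2A_4^{24}=\frac{\Xi^2}{\Theta\,\partial\Xi}.$$
\end{prop}

\begin{proof}
Call $\Psi$ and $\Phi$ the two left sides. Let $S$ be a K3 surface whose Picard group is generated by an ample $L$ of class $\beta$, with $\beta^2=2h-2$ and $h\geqslant2$. The space $P=P_{1-h+n}(S,\beta)$ is smooth. It is cut out in $S^{[n]}\times\PP^h$ by a regular section of $L^{[n]}\boxtimes\O(1)$. As $T_{S^{[n]}}$ is self-dual, $c(\Omega_P)$ equals the right side of \eqref{eq-normal}.

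We use \cite[Theorem 6]{MPT}, whose variables $(y,q)$ are our $(q,qw)$. It states that, for $0\leqslant g\leqslant h$,
$$\sum_{n\geqslant0}(-q)^n\int_{P_{1-h+n}(S,\beta)}c(\Omega_P)H^g=(-1)^{h-g}\,[w^{h-1}]\,\frac{\Xi^g}\Theta.$$
By Lemma \ref{lem-W}, this means that $[z^{h-g}]\,\Phi\Psi^{h-1}=[w^{h-1}]\,\Xi^g/\Theta$.

Now let $\widetilde\Psi=z/w$ and $\widetilde\Phi$ be the two right sides of the proposition. Changing variable in the residue gives
$$[z^{h-g}]\,\widetilde\Phi\widetilde\Psi^{h-1}=\mathrm{Res}\ z^{g-2}w^{1-h}\,\widetilde\Phi\,dz=[w^{h-1}]\,\Xi^g/\Theta.$$
So $\Phi\Psi^{h-1}\equiv\widetilde\Phi\widetilde\Psi^{h-1}$ modulo $z^{h+1}$ for all $h\geqslant2$. All four series are units. Dividing two consecutive congruences and letting $h$ grow gives $\Psi=\widetilde\Psi$, and then $\Phi=\widetilde\Phi$.
\end{proof}

\begin{coro}\label{coro-K0}
Let $S$ be a bielliptic surface ($\chi_S=0$) or an Enriques surface ($\chi_S=1$), and let $(g,\beta)$ be admissible. Then
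$$R_{g,\beta}\equiv[w^{\beta^2/2}]\ \Xi^{g-2}\,\partial\Xi\left(\frac{\Xi^2}{\Theta\,\partial\Xi}\right)^{\chi_S/2}\mod q^{\sfk(\beta)}.$$
\end{coro}

\begin{proof}
Here $\beta$ is ample, so $\sfk(\beta)\geqslant1$. We have $U_\delta=[z^\delta]\,\Psi^{\beta^2/2}\Phi^{\chi_S/2}$ with $\delta=\beta^2/2+1-g$. We change variable in the residue as above.
\end{proof}

In small codegree, the refined invariants of bielliptic surfaces thus depend only on $g$ and $\beta^2$. They do not see the type of the surface, nor the divisibility or the torsion part of $\beta$.

\subsection{Explicit computations}\label{sec-explicit}

\begin{prop}\label{prop-low}
We have
\begin{align*}
\log W&=c_2\log p-12\chi_SE_2\,v\\
&\quad+\Big((2K\beta-6\chi_S)E_2+(K^2+6\chi_S)\sfD E_2+K^2E_3\Big)v^2+O(v^3),\\
\log A_2&=2E_2\,v^2+(2E_2-3\sfD E_2-E_3)\,v^3+O(v^4).
\end{align*}
\end{prop}

\begin{proof}
The Chern numbers of line bundles on $\PP^2$ and $\PP^1\times\PP^1$ span $\QQ^4$. So we may assume that $S$ is toric and compute by localization.

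At a fixed point of $S$, let $\epsilon_1,\epsilon_2$ be the tangent weights, $\kappa=-\epsilon_1-\epsilon_2$ the weight of $K$, and $\ell$ the weight of $L$. The monomial ideals at this point are indexed by partitions $\nu$. Let $\omega_\nu$ be the value of $c(T)/e(T)$ at $\nu$. For a box $\square=(a,b)$, with $a,b\geqslant0$, put $c_\square=-a\epsilon_1-b\epsilon_2$. Then $W$ is the non-equivariant limit of the product, over the fixed points of $S$, of the series $\Omega\big(v/(1-v\ell)\big)$, where
$$\Omega(v)=\sum_\nu q^{|\nu|}\omega_\nu\prod_{\square\in\nu}\frac{1-v-vc_\square}{1-v\kappa-vc_\square}.$$
Let $\Lambda=(1+\epsilon_1)(1+\epsilon_2)/(\epsilon_1\epsilon_2)$. Carlsson and Okounkov \cite[Corollaries 1 and 3]{CO} proved that
$$\sum_\nu q^{|\nu|}\omega_\nu=p^\Lambda,\qquad\sum_\nu q^{|\nu|}\omega_\nu\sum_{\square\in\nu}c_\square=\tfrac12\kappa\Lambda(E_3-E_2)\,p^\Lambda.$$
The logarithm of the product over the boxes of $\nu$ is
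$$(\kappa-1)\Big(v|\nu|+\tfrac12v^2(\kappa+1)|\nu|+v^2\sum_\square c_\square\Big)+O(v^3).$$
Since $\sfD\log p=E_2$, we deduce that
$$\log\Omega(v)=\Lambda\log p+\Lambda(\kappa-1)\Big(vE_2+\tfrac12v^2\big(E_2+(\kappa-1)\sfD E_2+\kappa E_3\big)\Big)+O(v^3).$$
Summing over the fixed points with weight $\Lambda$ amounts to integrating over $S$ against $c(T_S)$, with $\kappa$ and $\ell$ replaced by $K$ and $\beta$. Moreover $c(T_S)(K-1)=-1+2K-12\chi_S\,\pt$. Replacing $v$ by $v+v^2\ell+O(v^3)$ and integrating gives the first formula.

The part of $\log W$ which is linear in $\beta$ comes from $\ell v^2\frac{\partial}{\partial v}\log\Omega$. Modulo $v^4$, it equals
$$\int_S\beta\,(2K-1)\Big(v^2E_2+v^3\big(E_2+(K-1)\sfD E_2+KE_3\big)\Big).$$
This gives the second formula.
\end{proof}

The values \eqref{eq-Q2} follow by substituting $v=s-s^2+O(s^3)$.

\begin{expl}
For plane quartics, $BG_{2,\beta}=3q^{-1}+21+3q$. Hence
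$$R_{2,\beta}=(1-q)^{14}(3+21q+3q^2)=3-21q-18q^2+\cdots.$$
Formula \eqref{eq-Q2} gives $p^3\,(3-54E_2+72E_2^2+15\sfD E_2+9E_3)=3-21q-18q^2+\cdots$.
\end{expl}

\begin{expl}
For a bielliptic surface and $g=2$, the asymptotic series $[s^1]AR$ is the constant $\beta^2/2$. We compare with the pearl diagram computation in \cite[Section 5.3]{Bl}, for a surface of type $(a1)$ and the numerical class $a\mathsf e+b\mathsf f$. The leading coefficient there is $4b$, and the next terms have codegree at least $ab/2$. This class has $4$ integral lifts, and fixing the linear system multiplies the count by $a$ \cite[Section 3.2]{Bl}. This agrees with our value $\beta^2/2=ab$ for each lift.
\end{expl}

\subsection{Quasi-modularity}
Let $\QMod=\QQ[E_2,E_4,E_6]$ be the ring of quasi-modular forms of mixed weight. It contains all the $E_{2j}$ and is stable under $\sfD$. For general quasi-modularity results on Hilbert schemes of surfaces with numerically trivial canonical class, see \cite{HM}. In our case there is a direct argument.

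\begin{theo}\label{theo-modular}
The series $C_1$ and $C_4/p$ belong to $\QMod[[s]]$. The coefficients $[s^3]C_2$ and $[s^2]C_3$ are not quasi-modular for any congruence subgroup.
\end{theo}

\begin{proof}
Write $\Xi=\frac w{1-w}+\Xi_+$, with $\Xi_+\in q\QQ[w][[q]]$. Then
$$v=\frac{1-w}{1+(1-w)\Xi_+}\in\QQ[w][[q]].$$
Proposition \ref{prop-K3} becomes a pair of identities in $\QQ[w][[q]]$:
$$wA_1^2=1-v,\qquad A_4^{24}\,\Theta\,\partial\Xi=(1-v)^2.$$
We may therefore substitute $w=e^x$ and expand in $x$. We have
\begin{align*}
\Xi_+&=\sum_{j,k\geqslant1}q^{jk}e^{jkx}\big(2j(\cosh kx-1)+2\sinh kx\big),\\
\log\frac\Theta{w(1-w)^2}&=-\sum_{j,k\geqslant1}\frac{q^{jk}}k\,e^{jkx}\,(20+4\cosh kx).
\end{align*}
The constant term of the second series is $-24\log p$. Every other $x$-coefficient of the two series is a linear combination of series $\sfD^aE_{2b}$. It follows that $v\in-x+x^2\QMod[[x]]$, and so $\QMod[[x]]=\QMod[[v]]=\QMod[[s]]$. Moreover $(1-w)^2\partial\Xi\in1+x\QMod[[x]]$. The two identities now show that $A_1$ and $A_4/p$ belong to $\QMod[[s]]$.

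By Proposition \ref{prop-low}, we have $[s^3]C_2\in-E_3+\QMod$ and $[s^2]C_3\in E_3+\QMod$. It remains to see that $E_3$ is not quasi-modular. Put $q=e^{-\varepsilon}$ and let $\varepsilon\to0^+$. By its transformation law, a quasi-modular form is a polynomial in $1/\varepsilon$ up to exponentially small terms. The Mellin transform of $E_3(e^{-\varepsilon})$ is $\Gamma(\sigma)\zeta(\sigma)\zeta(\sigma-2)$, which has a pole at every negative odd integer. So the asymptotic expansion of $E_3$ contains every odd positive power of $\varepsilon$.
\end{proof}

\end{document}
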